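\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness of constant $Q$-curvature metrics near the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gursky--Streets proved that the $\sigma_2$-Yamabe problem on a four-manifold has a unique solution in every admissible conformal class other than the round one. We study the same question for Branson's $Q$-curvature, of critical order $n$, in conformal classes close to the round sphere $S^n$. The answer depends on the dimension. For $n=4$ and $n=6$, every such class other than the round one contains exactly one metric of constant $Q$-curvature up to scaling. For every even $n\geq 8$ the number of these metrics can be arbitrarily large. The proof rests on an explicit formula for a reduced energy on hyperbolic space, which is geodesically convex for all perturbations precisely when $n\leq 6$.
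\end{abstract}

\maketitle

\section{Introduction}

The uniformization theorem gives a metric of constant curvature in each conformal class on a closed surface. It is unique up to scaling except on the sphere, where the M\"obius group produces a noncompact family. Gursky--Streets \cite{GS} found the same picture in dimension four. Write $A_g$ for the Schouten tensor, and call $g$ admissible if $\sigma_1(A_g)$ and $\sigma_2(A_g)$ are positive.

\begin{thm}[Gursky--Streets]\label{GS}
Let $(M^4,g)$ be closed, admissible and not conformally diffeomorphic to the round sphere. Then $[g]$ contains exactly one admissible metric of constant $\sigma_2$-curvature, up to scaling.
\end{thm}

Existence is due to Chang--Gursky--Yang \cite{CGY}. Uniqueness comes from the convexity of an energy along geodesics in the space of admissible metrics. The $C^{1,1}$ estimate of He \cite{He} for these geodesics leads to a direct proof; see also \cite{HXZ}. In \cite{GS2} Gursky--Streets developed a formal analogue in higher even dimensions for the renormalized volume coefficient $v_{n/2}$.

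The other natural extension of the Gauss curvature to even dimensions $n=2k$ is Branson's $Q$-curvature \cite{Branson}. It transforms by
\[
e^{nw}Q_{e^{2w}g}=Q_g+P_gw,
\]
where $P_g=(-\Delta)^k+\cdots$ is the critical GJMS operator \cite{GJMS}, and its integral is a conformal invariant. The existence of conformal metrics of constant $Q$-curvature is known in great generality \cite{CY, Brendle, DM, Ndiaye}. Much less is known about uniqueness. It follows from ordinary convexity if $P_g\geq0$ has only constants in its kernel and $\int Q\leq 0$. That convexity is lost when $\int Q>0$, and the uniqueness theorems that we know of in this range assume that the class contains an Einstein metric. The round sphere was treated in \cite{CY2, Lin, WX}. Positive Einstein classes were treated by V\'etois \cite{Vetois} for $n=4$ and by Lin--Wu \cite{LW} for $n=6$, using identities of Obata type.

We consider arbitrary conformal classes near the round metric $g_0$ of $S^n$. The solutions of fixed volume in $[g_0]$ form a copy of the hyperbolic space $\H^{n+1}$, and the question is how many of them survive a change of the conformal structure. For the Yamabe problem there is no bound \cite{AM, BeM}, while for $\sigma_2$ in dimension four exactly one survives, by Theorem \ref{GS}. Our main result answers the question for $Q$-curvature in all even dimensions.

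\begin{thm}\label{main}
Let $n\geq 4$ be even.
\begin{enumerate}
\item If $n=4$ or $n=6$, then $g_0$ has a $C^\infty$ neighborhood $\cU$ with the following property. If $g\in\cU$ is not conformally diffeomorphic to $g_0$, then $[g]$ contains exactly one metric of constant $Q$-curvature, up to scaling.
\item If $n\geq 8$, then for every $m$, every $C^\infty$ neighborhood of $g_0$ contains a metric $g$ such that $[g]$ contains $m$ pairwise non-homothetic metrics of constant $Q$-curvature.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (1) concerns all solutions. Nothing is assumed about their energy, their scalar curvature or their distance from $g$. Unlike Theorem \ref{GS}, however, it is local in the conformal class. We make no claim about classes far from the round one.
\end{rmk}

\begin{cor}\label{flow}
Let $n=4$ or $6$, and let $g$ be as in Theorem \ref{main}(1). Then the normalized $Q$-curvature flow converges to the same metric, up to scaling, from every initial metric in $[g]$. The functional
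\[
II(w)=\int (wP_gw+2Q_gw)\,dv_g-\frac2n\Big(\int Q_g\,dv_g\Big)\log\int e^{nw}dv_g
\]
has exactly one critical point modulo constants, and this is its global minimum.
\end{cor}

As in Theorem \ref{GS}, the mechanism is geodesic convexity. To an infinitesimal deformation $h$ of the conformal structure we attach a function $\Phi_h$ on $\H^{n+1}$, defined in \eqref{Phi}. Its gradient is the leading obstruction to continuing a round solution. We compute it exactly and prove the following.

\begin{thm}\label{convex}
If $n=4$ or $6$, then $\Phi_h$ is strictly geodesically convex for every nonzero transverse traceless tensor $h$. If $n\geq 8$, then $\Phi_h$ fails to be convex for some $h$.
\end{thm}

\begin{rmk}
Finite dimensional reduction near the sphere goes back to Ambrosetti--Malchiodi \cite{AM}. Superposing perturbations at different scales to create many solutions is an idea of \cite{BeM, Brendle2}. For $Q$-curvatures of order less than $n$, see \cite{BPS} for nonuniqueness and Gong--Kim--Wei \cite{GKW} for noncompactness. In those orders the reduced energy comes from the Hessian of the total $Q$-curvature. In the critical order this Hessian, found by M\o ller--\O rsted \cite{MO} and Matsumoto \cite{Mat}, is M\"obius invariant and does not distinguish the points of $\H^{n+1}$.

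The proof has two new ingredients. The first is a closed formula for the component of the second variation of $Q$ along the first spherical harmonics. It reduces convexity to a discrete Hardy inequality, whose sharp constant is exceeded exactly when $2n>15$. The second is an expansion that is uniform on all of $\H^{n+1}$. It allows us to account for every solution, however concentrated.
\end{rmk}

\section{Preliminary}

Throughout, $n=2k\geq4$ and $x$ is the position vector of $S^n\subset\R^{n+1}$. Integrals and $L^2$ products are taken with respect to the round probability measure $\mu$. We divide $Q$ and $P$ by $(n-1)!$. Then $Q_{g_0}=1$, and the eigenspace of $P_{g_0}$ for the eigenvalue $n$ is spanned by the components of $x$. Positive constants $c,C$ depend only on $n$ unless we say otherwise.

Let $h$ be a smooth trace-free symmetric endomorphism of $TS^n$. The metric $g_h=g_0(e^h\cdot,\cdot)$ has the round volume form, and each conformal class contains exactly one such metric. We write $P_h$ and $Q_h$ for its operator and curvature, and $\kappa_h=\int Q_h$. The metric $e^{2u/n}g_h$ has constant $Q$-curvature and the round volume if and only if
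\begin{equation}\label{eq}
P_hu+nQ_h=n\kappa_he^u,\qquad \int e^u=1.
\end{equation}
A M\"obius transformation $\gamma$ satisfies $\gamma^*g_h=|\gamma'|^2g_{\gamma^*h}$, where $h$ is pulled back as an endomorphism.

Let $\cL Y$ be the trace-free part of $L_Yg_0$, viewed as an endomorphism. We have the orthogonal splitting $h=\Pi h+\cL Y$, where $\Pi h$ is transverse traceless (TT). Since $\gamma^*\cL Y=\cL\gamma^*Y$, we have $\Pi\gamma^*=\Pi\gamma^*\Pi$. We need the following form of Ebin's slice theorem \cite{Ebin}.

\begin{lemma}\label{slice}
Given $N'$ and $\delta>0$, every metric sufficiently $C^\infty$-close to $g_0$ is conformally diffeomorphic to some $g_h$, with $h$ smooth, TT and $\|h\|_{C^{N'}}<\delta$.
\end{lemma}

\begin{proof}
Let $h(g)$ be the trace-free part of $\log(g_0^{-1}g)$. Consider the equation $\dv h((\exp Y)^*g)=0$ for a vector field $Y$ orthogonal to the conformal Killing fields. The left side is always orthogonal to these fields. Its linearization $\dv\cL$ is elliptic and invertible on their orthogonal complement. The implicit function theorem in H\"older spaces gives a small solution, which is smooth by elliptic regularity.
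\end{proof}

We recall the standard description of TT tensors on the sphere \cite{RO, Hig}. They split as $\bigoplus_{j\geq2}\cT_j$, where
\[
\nabla^*\nabla+2=\nu_j:=j(j+n-1)\quad\text{on }\cT_j.
\]
The Euclidean components of an element of $\cT_j$ are spherical harmonics of degree $j$. We write $h_j$ for the $\cT_j$-component of any trace-free $h$, and put
\[
\|h\|_*^2=\sum_j N_j\|h_j\|_{L^2}^2,\qquad N_j=j(j+1)\cdots(j+n-1).
\]
Thus $\|h\|_*$ is comparable to $\|\Pi h\|_{H^k}$.

Fix a unit vector $e\in\R^{n+1}$. Let $\zeta=e\cdot x$ and $X=\nabla\zeta$, and let $\gamma_t$ be the flow of $X$. If $o$ is the center of the ball model of $\H^{n+1}$, then $\gamma_t(o)$ is the unit speed geodesic with direction $e$. Under the stabilizer $O(n)$ of $e$, the space $\cT_j$ splits without multiplicity into types $(\ell,s)$, with $2\leq\ell\leq j$ and $s\in\{0,1,2\}$. The type $(\ell,s)$ is that of the TT symmetric $s$-tensors of degree $\ell$ on $S^{n-1}$.

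Let $h\in\cT_j$ be nonzero of type $(\ell,s)$. Insert $X$ in $2-s$ of its slots and restrict the result to the spheres $\zeta=\text{const}$. In a frame parallel along meridians one obtains a fixed nonzero tensor on $S^{n-1}$ times a function $F_{j\ell}(\zeta)$. This function is the profile of the scalar spherical harmonics of degree $j$ and $O(n)$-degree $\ell$.

\begin{prop}\label{strings}
The space of TT tensors is an orthogonal sum of subspaces, which we call strings, with the following properties. A string has a type $(\ell,s)$ and a $\|\cdot\|_*$-orthonormal basis $w_j\in\cT_j$, $j\geq\ell$, such that
\begin{equation}\label{K}
\begin{split}
\Pi L_Xw_j&=-c_jw_{j+1}+c_{j-1}w_{j-1},\\
\Pi(\zeta w_j)&=\frac{c_j}{j}\,w_{j+1}+\frac{c_{j-1}}{j+n-1}\,w_{j-1}.
\end{split}
\end{equation}
Here $c_j\geq0$ is given, with $q=j+k$, $\alpha=\ell+k-1$ and $\beta=s+k-2$, by
\begin{equation}\label{c}
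c_j^2=\frac{(q^2-\alpha^2)(q^2-\beta^2)}{4q^2-1}.
\end{equation}
In particular $\|\gamma^*h\|_*=\|h\|_*$ for every M\"obius transformation $\gamma$.
\end{prop}

\begin{proof}
Let $h\in\cT_j$. Looking at Euclidean components, we see that $\Pi(\zeta h)\in\cT_{j-1}\oplus\cT_{j+1}$. Since $\nabla X=-\zeta\,\mathrm{Id}$, we have $L_Xh=\nabla_Xh$. The identity $\nabla^*\nabla(\zeta h)=n\zeta h-2\nabla_Xh+\zeta\nabla^*\nabla h$ then gives
\begin{equation}\label{ladder}
\Pi L_Xh=-j(\zeta h)_{j+1}+(j+n-1)(\zeta h)_{j-1}.
\end{equation}
The same formula holds for scalar harmonics. By Schur's lemma we can choose strings with $L^2$-orthonormal bases in which $\Pi\zeta$ has off-diagonal entries $\xi_j\geq0$. Since $jN_{j+1}=(j+n)N_j$, rescaling the basis gives \eqref{K} with $c_j^2=j(j+n)\xi_j^2$.

By conformal covariance of the divergence, $L_X-n\zeta$ maps TT tensors to TT tensors. By \eqref{ladder}, the product of its entries from $j$ to $j+1$ and from $j+1$ to $j$ is $-j(j+n)\xi_j^2$. On the profiles $F_{j\ell}$ this operator acts as $X-(n-2+s)\zeta$. So the same product equals $-(j+2-s)(j+n-2+s)\chi_j^2$, where
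\[
\chi_j^2=\frac{(j+1-\ell)(j+\ell+n-1)}{(2j+n-1)(2j+n+1)}
\]
comes from the three-term recurrence of scalar harmonics. This is \eqref{c}. The last assertion holds because $\Pi L_X$ is skew-symmetric, by \eqref{K}.
\end{proof}

We now define the reduced energy. For $0\leq m<k$ let
\begin{gather*}
A_m=(-1)^m\prod_{i=1}^m\frac{n+1-2i}{n-2i},\qquad
\sum_m\psi_mz^m=\sqrt{1+z}\,\Big(\sum_{m<k}A_mz^m\Big)^2,\\
\theta_m=(-1)^m\psi_m\prod_{i=1}^m\frac{2i(k-i)(k+i-1)}{2i+1}.
\end{gather*}
We will use only the values
\begin{equation}\label{theta}
\theta_0=1,\qquad \theta_1=\frac{n(3n-2)}{12},\qquad\text{and}\quad \theta_2=\frac{252}{5}\ \text{ when } n=6.
\end{equation}
Put
\begin{equation}\label{d}
d(q)=\sum_{m=0}^{k-1}\frac{\theta_m}{(q-m)(q-m+1)\cdots(q+m)},\qquad d_j=d(j+k).
\end{equation}
Let $\lambda_2=0$ and $\lambda_{j+1}=\lambda_j+d_j$, so that $\lambda_j=\log j+O(1)$. For $p=\gamma(o)\in\H^{n+1}$ we define
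\begin{equation}\label{Phi}
\Phi_h(p)=\sum_j\lambda_j\|(\gamma^*h)_j\|_*^2.
\end{equation}
This depends only on $p$ and $\Pi h$, and $\Phi_h\circ\gamma=\Phi_{\gamma^*h}$.

Let $a_j$ be the coordinates of $\Pi h$ in a string, and let $B$ be the bounded symmetric operator $Bw_j=-c_jd_jw_{j+1}-c_{j-1}d_{j-1}w_{j-1}$. By \eqref{K}, the first two derivatives of $\Phi_h(\gamma_t(o))$ at $t=0$ are
\begin{align}
\Phi_h'&=\langle B\Pi h,\Pi h\rangle_*=-2\sum c_jd_ja_ja_{j+1},\label{first}\\
\Phi_h''&=2\sum(c_j^2d_j-c_{j-1}^2d_{j-1})a_j^2-2\sum c_jc_{j+1}(d_j-d_{j+1})a_ja_{j+2},\label{second}
\end{align}
where the sums run over $j$ and over all strings. The next two propositions are proved in the Appendix.

\begin{prop}\label{variation}
If $h$ is TT, then $Q_{th}=1+t^2Q^{(2)}+O(t^3)$ and $\int\zeta\,Q^{(2)}=c\,\Phi_h'$, with $c=c(n)>0$.
\end{prop}

\begin{prop}\label{sign}
\begin{enumerate}
\item If $n=4$ or $6$, then $\nabla^2\Phi_h\geq c\|\Pi\gamma^*h\|^2_{L^2}$ at the point $\gamma(o)$.
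\item If $n\geq8$, there is a smooth TT tensor $h$ of type $(2,0)$ with $\Phi_h'>\|h\|_*^2$.
\end{enumerate}
\end{prop}

\section{A priori estimates}

We fix a large integer $N=N(n)$ and consider smooth trace-free $h$ with $\|h\|_{C^N}<\ep_0$, where $\ep_0$ is small. We call a quantity \emph{uniformly smooth in $h$} if, for $m\leq3$, its derivative in directions $h^1,\dots,h^m$ is bounded by $C\prod\|h^i\|_{C^N}$.

\subsection{The uniform reduction}
The operator $P_h$ is self-adjoint, annihilates constants and is close to $P_0$. So it is nonnegative and its kernel consists of the constants. Let $G_hf$ be the mean-zero solution of $P_hv=f-\int f$, and let $G_h(x,y)$ be its kernel. In our normalization $G_0(x,y)=-2\log|x-y|+\text{const}$.

\begin{lemma}\label{green}
The kernel $E_h=G_h-G_0$ is bounded, and it is uniformly smooth in $h$ with values in $L^\infty(S^n\times S^n)$.
\end{lemma}

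\begin{proof}
Extend $h(y)$ by zero on the normal line, and set
\[
K_h(x,y)=-\log\langle e^{h(y)}(x-y),x-y\rangle.
\]
Then $K_h-K_0$ is bounded and uniformly smooth in $h$. Since $\det e^{h(y)}=1$, the leading term of $K_h(\cdot,y)$ is the fundamental solution of the principal part of $P_h$ frozen at $y$. Hence $P_hK_h(\cdot,y)=\delta_y+R_h(\cdot,y)$, where $R_h$ and its $h$-derivatives are $O(|x-y|^{1-n})$. Therefore
\[
G_h(\cdot,y)=K_h(\cdot,y)-\int K_h(\cdot,y)-G_hR_h(\cdot,y).
\]
Fix $1<r<n/(n-1)$. By elliptic theory $G_h:L^r\to W^{n,r}\subset L^\infty$ is uniformly smooth in $h$. So is $R_h(\cdot,y)\in L^r$, uniformly in $y$. The lemma follows.
\end{proof}

Given a M\"obius transformation $\gamma$, we consider the following relaxed form of \eqref{eq} for $\gamma^*h$. The unknowns are $u$ and a vector $V\in\R^{n+1}$:
\begin{equation}\label{relaxed}
P_{\gamma^*h}(u-V\cdot x)+nQ_{\gamma^*h}=n\kappa_he^u,\qquad\int e^u=1,\qquad \int xe^u=0.
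\end{equation}
The derivatives of $\gamma^*h$ need not be small, so we pass to an integral equation. Write $\log|\gamma'|=-b+\text{const}$, where $b=\log(1+\xi\cdot x)$ and $|\xi|=\tanh\dist(o,\gamma(o))$. We have
\begin{gather*}
P_{\gamma^*h}(f\circ\gamma)=|\gamma'|^n(P_hf)\circ\gamma,\qquad
Q_{\gamma^*h}=|\gamma'|^nQ_h\circ\gamma+P_{\gamma^*h}b,\\
G_0(\gamma x,\gamma y)=G_0(x,y)+b(x)+b(y)+\text{const}.
\end{gather*}
Put $v=u+n(1-\kappa_h)b$ and $\omega=e^{n(\kappa_h-1)b}$, so that $e^u=\omega e^v$. The first equation of \eqref{relaxed} says that, for some constant $a$,
\begin{equation}\label{integral}
\begin{split}
v(x)-V\cdot x-a={}&n\kappa_h\int\big(G_0(x,y)+E_h(\gamma x,\gamma y)\big)\,\omega e^v\,d\mu(y)\\
&-n(G_hQ_h)(\gamma x).
\end{split}
\end{equation}

\begin{prop}\label{reduction}
There are $\delta,\ep_0>0$ such that, for $\|h\|_{C^N}<\ep_0$ and every $\gamma$, the system \eqref{relaxed} has exactly one solution with $\|v\|_{L^\infty}<\delta$. This solution is smooth and $\|v\|_{L^\infty}\leq C\|h\|_{C^N}$. The vector $V=V(h,\gamma)$ is uniformly smooth in $h$, with constants independent of $\gamma$.
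\end{prop}

\begin{proof}
For $\xi\neq0$ we have $\frac12(1+x\cdot\xi/|\xi|)\leq 1+\xi\cdot x\leq2$. So $\omega\in L^2$ is a smooth function of $\kappa_h$ near $1$, with bounds independent of $\xi$. Also $G_0$ maps $L^2$ to $L^\infty$, and composition with $\gamma$ preserves sup norms. By Lemma \ref{green}, equation \eqref{integral} and the two constraints therefore define a map of $(v,V,a)\in L^\infty\times\R^{n+1}\times\R$ and $h$, whose derivatives up to order three are bounded near the origin independently of $\gamma$.

At $h=0$ this map does not depend on $\gamma$, and its linearization at the origin is
\[
(v,V,a)\mapsto\Big(v-nG_0v-V\cdot x-a,\ \int v,\ \int xv\Big).
\]
This is an isomorphism, because $G_0$ is compact and the kernel and cokernel of $1-nG_0$ are spanned by the components of $x$. Note also that \eqref{integral} determines $V$ and $a$ from $v$. The implicit function theorem and elliptic regularity finish the proof.
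\end{proof}

\subsection{$C^0$ estimates}
We show that the reduction captures every solution.

\begin{prop}\label{C0}
Suppose $\ep_0$ is small and $\tilde u$ solves \eqref{eq}. Then there is a $\gamma$ such that the function $u$ defined by $e^u\mu=\gamma^*(e^{\tilde u}\mu)$ is the solution given by Proposition \ref{reduction}. In particular $V(h,\gamma)=0$.
\end{prop}

\begin{proof}
For every $\gamma$ the corresponding $v$ solves \eqref{integral} with $V=0$. Take solutions for a sequence $h^i\to0$ in $C^N$. It suffices to find $\gamma^i$, along a subsequence, such that $\int xe^{u_i}=0$ and $v_i\to0$ uniformly. For any choice of $\gamma^i$ we have
\begin{equation}\label{approx}
v_i=n\kappa_iG_0(e^{u_i})+a_i+o(1)
\end{equation}
uniformly, where $\kappa_i\to1$. Moreover $\omega_i\to1$ in $L^r$ for every finite $r$.

Identify $S^n\setminus\{\infty\}$ with $\R^n$. First choose similarities $\gamma^i$ such that every unit ball has $e^{u_i}\mu$-measure at most $1/4$, with equality for $B_1(0)$. As in Brezis--Merle \cite{BM}, Jensen's inequality shows that $\exp(n\kappa_iG_0e^{u_i})$ is bounded in $L^{3/2}_{loc}(\R^n)$. It is also bounded below by a positive constant. Since $B_1(0)$ has mass $1/4$, the $a_i$ are bounded. So $e^{u_i}$ is locally bounded in $L^r$ for some $r>1$. By \eqref{approx}, a subsequence of $v_i$ converges locally uniformly on $\R^n$.

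Write the limit measure on $\R^n$ as $e^{nw}dx/|S^n|$. The remaining mass lies at $\infty$. Since the total mass is one, the limit of \eqref{approx} reads
\[
w(x)=\frac{2}{|S^n|}\int_{\R^n}\log\frac{1+|y|}{|x-y|}\,e^{nw(y)}dy+\text{const}.
\]
Every finite volume solution of this equation is the conformal factor of a round metric of volume $|S^n|$; see \cite{Lin, WX} and \cite[Theorem 2]{Mar}. So no mass is lost at $\infty$.

After composing with a fixed M\"obius transformation, we have $e^{u_i}\mu\to\mu$ weakly. By Hersch's lemma \cite{Hersch}, a further composition makes $\int xe^{u_i}=0$. Since $\mu$ has no atoms and is itself balanced, these last transformations subconverge to a rotation, and we still have $e^{u_i}\mu\to\mu$. Now all small balls of $S^n$ have small mass. So the preceding argument applies on the whole sphere and gives $v_i\to0$ uniformly.
\end{proof}

\subsection{The expansion of the obstruction}
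Write $V(h)=V(h,\mathrm{id})$. This map is $O(n+1)$-equivariant. By the uniqueness in Proposition \ref{reduction},
\begin{equation}\label{equiv}
V(h,\gamma)=V(\gamma^*h)
\end{equation}
whenever $\|h\|_{C^N}$, $\|\gamma^*h\|_{C^N}$ and $|1-\kappa_h|\,\|b\|_{L^\infty}$ are all small.

\begin{prop}\label{expansion}
We have $V(0)=0$ and $DV(0)=0$. The quadratic Taylor term $V_2$ of $V$ satisfies $V_2(h)\cdot e=c_0\Phi_h'$ for all trace-free $h$, where $c_0=c_0(n)>0$. For every $\gamma$,
\begin{equation}\label{uniform}
|V(h,\gamma)-V_2(\gamma^*h)|\leq C\|h\|^3_{C^N}.
\end{equation}
\end{prop}

\begin{proof}
First let $h$ be TT, and let $(u,V)$ solve \eqref{relaxed} for $th$ and $\gamma=\mathrm{id}$. Since $Q_{th}=1+O(t^2)$, both $u$ and $V$ are $O(t^2)$. Pair the $t^2$ term of the equation with $\zeta$ and use $P_0\zeta=n\zeta$. By Proposition \ref{variation} we get
\[
V_2(h)\cdot e=(n+1)\int\zeta\,Q^{(2)}=c_0\Phi_h'.
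\]

Next consider $h+\cL Y$. After adding a conformal Killing field to $Y$, we may assume $\int x\dv Y=0$. Let $\phi_t$ be the flow of $Y$. The center of mass of $e^{u'}\mu:=\phi_t^*(e^u\mu)$ is $O(t^2)$. We make it zero by composing $\phi_t$ with a M\"obius transformation that is $O(t^2)$ from the identity. The metric $\phi_t^*g_{th}$ is then conformal to $g_{h(t)}$, where $h(t)=t(h+\cL Y)+O(t^2)$. By naturality,
\[
P_{h(t)}\big(u'-V\cdot(x\circ\phi_t)\big)+nQ_{h(t)}=n\kappa_{h(t)}e^{u'}.
\]
So $(u',V)$ solves \eqref{relaxed} for $h(t)$ up to an error $O(t|V|)=O(t^3)$. Local invertibility gives $V(h(t))=V(th)+O(t^3)$. It follows first that $DV(0)=0$, and then that $V_2(h+\cL Y)=V_2(h)$.

Finally, for fixed $\gamma$, the identity \eqref{equiv} holds for $th$ when $t$ is small. So the second order Taylor polynomial of $V(\cdot,\gamma)$ is $V_2(\gamma^*\cdot)$, and \eqref{uniform} follows from Proposition \ref{reduction}.
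\end{proof}

\begin{rmk}\label{ricci}
The proof also shows that, for any trace-free $h$, the metric $e^{2u/n}g_{th}$ given by the reduction is isometric to $g_{t\Pi h}+O(t^2)$. Its trace-free Ricci tensor therefore has $L^2$ norm $\frac{|t|}2\|(\nabla^*\nabla+2)\Pi h\|_{L^2}+O(t^2)$.
\end{rmk}

\subsection{Existence and uniqueness when $n=4,6$}

\begin{proof}[Proof of Theorem \ref{main}(1)]
There is $L=L(n)$ such that, for TT tensors $h$ and $r=\dist(o,\gamma(o))$,
\begin{equation}\label{growth}
\|\gamma^*h\|_{C^{N+1}}\leq Ce^{Lr}\|h\|_{C^{N+1}},\qquad
\|\Pi\gamma^*h\|_{L^2}\geq ce^{-Lr}\|h\|_{L^2}.
\end{equation}
The second inequality follows from $h=\Pi(\gamma^{-1})^*\Pi\gamma^*h$. Fix $\eta>0$ with $(1+nL)\eta=1/10$.

By Lemma \ref{slice} we may assume $g=g_h$, where $h$ is TT and as small as we wish in a fixed $C^{N'}$. Since the class is not round, $\ep:=\|h\|_{L^2}>0$. We take $N'$ so large that interpolation gives
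\[
\|h\|_{C^{N+1}}\leq C\ep^{1-\eta}.
\]
Put $D=n\eta\log(1/\ep)$. We treat the regions $r\geq D$ and $r\leq D$ separately.

\emph{The region $r\geq D$.} We have $\|h\|_*\geq\ep$ and $\lambda_j=\log j+O(1)$. Jensen's inequality with the weights $\|h_j\|_*^2/\|h\|_*^2$ gives
\[
\frac{\Phi_h(o)}{\|h\|_*^2}\leq\log\frac{\|h\|_{H^{k+1}}}{\|h\|_*}+C\leq\frac Dn+C.
\]
Given a unit vector $e$, choose $Y$ such that $h'=h-\cL Y$ vanishes at $e$ and $\|h'\|_{C^1}\leq C\|h\|_{C^1}$. Then
\[
|\gamma_r^*h'|(x)=|h'|(\gamma_rx)\leq \frac{C\exp(-r)\,\|h\|_{C^1}}{\dist(x,-e)}.
\]
Hence $\|\Pi\gamma_r^*h\|_{L^2}\leq C\exp(-r)\,\ep^{1-\eta}$. Since $\|\gamma_r^*h\|_*=\|h\|_*$ and $N_j$ is comparable to $j^n$, Jensen's inequality also gives
\[
\frac{\Phi_h(\gamma_r(o))}{\|h\|_*^2}\geq\frac2n\log\frac{\|h\|_*}{\|\Pi\gamma_r^*h\|_{L^2}}-C\geq\frac2n\Big(r-\frac Dn\Big)-C.
\]
For small $\ep$ we conclude that $\Phi_h(\gamma_D(o))-\Phi_h(o)\geq\ep^2D/(4n)$. By Proposition \ref{sign}(1), $\Phi_h$ is convex. So its radial derivative is at least $\ep^2/(4n)$ at every distance $r\geq D$. By \eqref{uniform},
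\begin{equation}\label{outward}
V(h,\gamma_r)\cdot e\geq c\ep^2-C\ep^{3-3\eta}>0\qquad (r\geq D).
\end{equation}
Every M\"obius transformation is some $\gamma_r$ composed with an element of $O(n+1)$. So $V(h,\gamma)\neq0$ when $\dist(o,\gamma(o))\geq D$.

\emph{The region $r\leq D$.} Here \eqref{growth} gives
\[
\|\gamma^*h\|_{C^{N+1}}\leq C\ep^{9/10},\qquad \|\Pi\gamma^*h\|_{L^2}\geq c\ep^{11/10}.
\]
Also $|1-\kappa_h|\,\|b\|_{L^\infty}\leq C\ep^{1-\eta}(D+1)$, so \eqref{equiv} applies. By equivariance, $Z(\gamma(o))=\gamma_*V(\gamma^*h)$ defines a vector field on the closed ball of radius $D$ in $\H^{n+1}$. Along the geodesic $p(t)=\gamma\gamma_t(o)$ we have $\langle Z,\dot p\rangle=V(\gamma_t^*\gamma^*h)\cdot e$. Propositions \ref{reduction}, \ref{expansion} and \ref{sign}(1) give, at $t=0$,
\[
\frac{d}{dt}\langle Z,\dot p\rangle\geq c_0\nabla^2\Phi_h(\dot p,\dot p)-C\|\gamma^*h\|^3_{C^{N+1}}\geq c\ep^{22/10}-C\ep^{27/10}>0.
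\]
The ball is convex, so $Z$ has at most one zero. By \eqref{outward}, $Z$ points outward on the boundary, so it has exactly one.

This zero gives a metric of constant $Q$-curvature in $[g_h]$. By Proposition \ref{C0}, every solution of \eqref{eq} comes from this zero. By Proposition \ref{reduction}, the zero determines the solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
The second variation formula of \cite{MO, Mat} gives $\kappa_h=1-c\|h\|_*^2+O(\|h\|^3_{C^N})$. In the setting above this is less than $1$. Brendle \cite{Brendle} proved that the flow converges to a metric of constant $Q$-curvature whenever $P\geq0$ has only constants in its kernel and $\int Q$ is less than its value on the round sphere. The limit is unique up to scaling by Theorem \ref{main}(1). The flow decreases $II$, so the limit minimizes $II$.
\end{proof}

\subsection{Nonuniqueness when $n\geq8$}
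Fix $e$, and let $\iota\in O(n+1)$ fix $e$ and act by $-1$ on $e^\perp$. It commutes with $\gamma_t$ and acts trivially on tensors of type $(2,0)$. Points have zero $H^k$-capacity in dimension $2k$. So we can cut off the tensor of Proposition \ref{sign}(2) and obtain a smooth, trace-free, $\iota$-invariant tensor $h^0$ that vanishes near $\pm e$ and satisfies
\[
\|h^0\|_*=1,\qquad F(0)>1,\qquad\text{where } F(t)=\frac{d}{dt}\Phi_{h^0}(\gamma_t(o)).
\]

\begin{lemma}\label{limit}
Let $h^t=\Pi\gamma_t^*h^0$. As $t\to\pm\infty$, we have $h^t\to0$ in $H^{k-1}$ and $\|Bh^t\mp h^t\|_*\to0$. In particular $F(t)\to\pm1$.
\end{lemma}

\begin{proof}
By \eqref{K} and \eqref{d}, the entries of $B+\Pi\zeta$ in a string are $O(1/j)$, uniformly in the type. Also $\zeta\cL Y-\cL(\zeta Y)$ is of order zero in $Y$. Hence $B\Pi+\Pi\zeta$ is bounded from $H^{k-1}$ to $H^k$ on trace-free tensors.

As $t\to\pm\infty$, the tensor $\gamma_t^*h^0$ is a dilate of $h^0$, supported within distance $C\exp(-|t|)$ of $\mp e$. By scaling, it is bounded in $H^k$ and tends to zero in $H^{k-1}$, and $(\zeta\pm1)\gamma_t^*h^0\to0$ in $H^k$. This proves the first two assertions, and the last follows from \eqref{first}.
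\end{proof}

Since $F(0)>F(+\infty)$, the function $\Phi_{h^0}=\Phi_{\Pi h^0}$ is not convex. Together with Proposition \ref{sign}(1), this proves Theorem \ref{convex}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Choose $t_0>0$ with $F(-t_0)<0$. For small $\eta>0$ let $\eta_i=\eta^i$ for $1\leq i\leq m$, and let $\eta_{m+1}^2=\sum_{i\leq m}\eta_i^2$. For large $T$ put
\[
h=\sum_{i=1}^{m+1}\eta_i\,\gamma_{-iT}^*h^0,\qquad F_T(t)=\frac{d}{dt}\Phi_h(\gamma_t(o)).
\]
By the invariance of $\|\cdot\|_*$ and Lemma \ref{limit}, we have $\langle h^t,h^{t'}\rangle_*\to0$ as $|t-t'|\to\infty$. Using Lemma \ref{limit} again, we see that the cross terms in $F_T(iT+t)$ tend to zero as $T\to\infty$. Thus, for $i\leq m$ and $t\in[-t_0,0]$,
\[
F_T(iT+t)\longrightarrow\sum_{l<i}\eta_l^2+\eta_i^2F(t)-\sum_{l>i}\eta_l^2=\eta_i^2(F(t)-1)-2\sum_{i<l\leq m}\eta_l^2 .
\]
For small $\eta$ this limit is negative at $t=-t_0$ and positive at $t=0$. Since $k-1\geq2$, Lemma \ref{limit} also gives, for large $T$,
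\begin{equation}\label{sizes}
C_1^{-1}\eta^i\leq\|(\nabla^*\nabla+2)\Pi\gamma_{iT+t}^*h\|_{L^2}\leq C_1\eta^i\qquad(-t_0\leq t\leq0),
\end{equation}
where $C_1$ depends only on $h^0$ and $t_0$. We fix a small $\eta<C_1^{-2}$, and then a large $T$.

For small $\ep$ and $t$ in a bounded interval, the vector $V(\ep\gamma_t^*h)$ is fixed by $\iota$. So it is a multiple of $e$, and by Proposition \ref{expansion} the multiple is $c_0\ep^2F_T(t)+O(\ep^3)$. It therefore vanishes at some $t_i\in(iT-t_0,iT)$, for each $i\leq m$. We obtain $m$ metrics of constant $Q$-curvature and equal volume in $[g_{\ep h}]$. By Remark \ref{ricci} and \eqref{sizes}, their trace-free Ricci tensors have distinct $L^2$ norms when $\ep$ is small. So no two of them are homothetic. Finally, $g_{\ep h}\to g_0$ in $C^\infty$ as $\ep\to0$.
\end{proof}

\section{Appendix}

\subsection{The second variation of $Q$}
We prove Proposition \ref{variation}, using the following result of Fefferman--Graham \cite{FG}. Let $g_+$ be the formal Poincar\'e metric of $g$, in normal form with defining function $r$. Then $\Delta_{g_+}U=-n+O(r^{n+1}\log r)$ has a solution
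\[
U=\log r+\mathcal A+\mathcal Br^n\log r+O(r^n),\qquad \mathcal A|_{r=0}=0,
\]
unique modulo $O(r^n)$, and $\mathcal B|_{r=0}=(-1)^{k+1}cQ_g$ with $c=c(n)>0$.

Put $r=2\exp(-\rho)$ and $z=\sinh^{-2}\rho$. Then $\coth\rho=\sqrt{1+z}$ and $z'=-2z\sqrt{1+z}$, where in this subsection a prime on a function of $\rho$ denotes $\partial_\rho$. For $g=g_{th}$ with $h$ TT, write
\[
g_+=d\rho^2+\sinh^2\rho\;\hat g_\rho,\qquad w=\log(dv_{\hat g_\rho}/dv_{g_0}).
\]
With $S=\coth\rho+\frac12\hat g_\rho^{-1}\hat g_\rho'$, the tangential and normal Einstein equations are
\begin{equation}\label{einstein}
S'+(\operatorname{tr}S)S=z\,Ric(\hat g_\rho)+n,\qquad
(z^{-1}w')'=-\tfrac14z^{-1}|\hat g_\rho'|^2.
\end{equation}
The first holds modulo $z^k$. The second holds through order $z^k$ and determines the $z^k$ coefficient of $w$; see \cite{FG2}. With $J=\sigma_1(A_g)$, the expansion of $w$ begins with $-\frac12(J-k)z$.

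\emph{The first variation.} By \eqref{einstein}, we have $\hat g_\rho=g_0(1+t\sum f_jh_j)+O(t^2)$, where $f_j''+n\coth\rho\,f_j'=\nu_jzf_j$ and $f_j=1$ at $z=0$. Thus
\[
f_j={}_2F_1\Big(\frac j2,\frac{1-j-n}2;1-k;-z\Big)\mod z^k.
\]
In particular $w=O(t^2)$. So the first variations of $U$ and $Q$ vanish.

\emph{Reduction to one coefficient.} For a function depending on $t$, let a bar denote the integral of $\zeta$ times its $t^2$ coefficient. At $t=0$ the function $\varphi=-U'$ solves $\varphi'+n\coth\rho\,\varphi=n$. Hence
\[
\varphi=\sqrt{1+z}\sum_{m<k}A_mz^m+O(r^n\log r),\qquad \varphi''+n\coth\rho\,\varphi'-nz\varphi=0.
\]
The equation for $U$ gives $\bar U''+n\coth\rho\,\bar U'-nz\bar U=\varphi\bar w'$. Therefore
\[
\big(z^{-k}(\varphi\bar U'-\varphi'\bar U)\big)'=z^{-k}\varphi^2\bar w'+o(1).
\]
We compare the constant terms of the expansions in $r$. On the left only the logarithmic term of $\bar U$ contributes, and it gives $n\bar{\mathcal B}$. For a Laurent series $f$ in $z$, the constant term in $r$ is the residue of $f\,dr/r$, and so it equals the coefficient $[z^0]\,(f/\sqrt{1+z})$. Put $y=-\bar w'/(2z)$. We obtain
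\begin{equation}\label{coefficient}
\int\zeta\,Q^{(2)}=(-1)^kc\,[z^{k-1}]\Big(y\sum_m\psi_mz^m\Big),\qquad c>0.
\end{equation}

\emph{The function $y$.} Let $I_j=\int\zeta\langle h_j,h_{j+1}\rangle$. The tensor $A_g-Jg$ is divergence free, so it is $L^2$-orthogonal to $L_Xg$. The trace of $L_Xg$ is $-2n\zeta$, and its trace-free part is $tL_Xh+O(t^2)$. The trace-free part of $A_g$ is $\frac{t}{2(n-2)}\sum\nu_jh_j+O(t^2)$. By \eqref{ladder},
\[
2(n-1)\bar J=-\frac{1}{2(n-2)}\sum_j\big((j+n)\nu_j-j\nu_{j+1}\big)I_j=-\frac12\sum_jj(j+n)I_j.
\]
At $z=0$ we have $y=-\bar J/2$. Together with the second equation of \eqref{einstein}, this gives
\begin{equation}\label{y}
y|_{z=0}=\sum_j\frac{j(j+n)}{8(n-1)}I_j,\qquad y'=\frac1{4z}\sum_jf_j'f_{j+1}'I_j .
\end{equation}
Put $a=(j+2)/2$ and $b=(3-j-n)/2$, so that $a+b-\frac12=2-k$. Differentiating, and applying Euler's transformation to the second function, we find
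\begin{align*}
f_j'&=\frac{\nu_jz\sqrt{1+z}}{n-2}\,{}_2F_1(a,b;2-k;-z),\\
f_{j+1}'&=\frac{\nu_{j+1}z}{n-2}\,{}_2F_1(a,b-1;2-k;-z).
\end{align*}
Orr's product formula \cite[\S10.1]{Bailey} states that
\begin{multline*}
{}_2F_1(a,b;a+b-\tfrac12;-z)\;{}_2F_1(a,b-1;a+b-\tfrac12;-z)\\
={}_3F_2(2a,2b-1,a+b-1;\,2a+2b-2,a+b-\tfrac12;\,-z).
\end{multline*}
We use it only through order $z^{k-2}$. No denominator vanishes in that range, so it holds by continuity in the parameters. Integrating \eqref{y} term by term, we get, modulo $z^k$,
\[
y=\sum_j\frac{j(j+n)}{8(n-1)}I_j\;{}_3F_2\Big(j+1,1-j-n,\frac{1-n}2;\,2-n,1-k;\,-z\Big).
\]
Let $\tau_i$ be the $z^i$ coefficient of this ${}_3F_2$, and let $q=j+k$. Then $\tau_0=1$ and
\[
\frac{\tau_{k-1-m}}{\tau_{k-m}}=-\frac{2m(k-m)(k+m-1)}{(2m+1)(q^2-m^2)}\qquad(1\leq m\leq k-1).
\]
Hence $\tau_{k-1}=(-1)^{k-1}c\prod_{m=1}^{k-1}(q^2-m^2)$. By the definition \eqref{d}, we also have $\sum_m\psi_m\tau_{k-1-m}=\tau_{k-1}\,q\,d(q)$. Since $j(j+n)\,q\prod_{m=1}^{k-1}(q^2-m^2)=jN_{j+1}$, formula \eqref{coefficient} becomes
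\[
\int\zeta\,Q^{(2)}=-c\sum_jd_j\,jN_{j+1}I_j .
\]
By \eqref{K}, $jN_{j+1}I_j$ is the sum of $c_ja_ja_{j+1}$ over all strings. Comparing with \eqref{first} proves Proposition \ref{variation}. \qed

\subsection{The convexity of $\Phi_h$}

\begin{proof}[Proof of Proposition \ref{sign}(1)]
Since $\Phi_h\circ\gamma=\Phi_{\gamma^*h}$ and $e$ is arbitrary, it suffices to show that \eqref{second} is at least $c\sum a_j^2/j^2$ on each string. We use $q=j+k\geq\alpha+1$ as the index. Recall that $\alpha\geq k+1$ and $k-2\leq\beta\leq k$. Put
\[
p(y)=(y-\alpha^2)(y-\beta^2),\qquad\sigma=\alpha^2+\beta^2,\qquad y_q=q^2+q+\tfrac12 .
\]
With $a_j=\sqrt{2q-1}\,b_q$, the form \eqref{second} is $2\sum D_qb_q^2-2\sum \tilde M_qb_qb_{q+2}$, where
\begin{align*}
D_q&=\frac{p(q^2)\,d(q)}{2q+1}-\frac{p((q-1)^2)\,d(q-1)}{2q-3},\\
\tilde M_q&=\sqrt{p(q^2)\,p((q+1)^2)}\;\frac{d(q)-d(q+1)}{2q+1}.
\end{align*}
By \eqref{theta}, $d$ is positive and decreasing for $q\geq k$. The arithmetic-geometric mean inequality, applied to each factor of $p$, gives
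\[
0\leq\tilde M_q\leq M_q:=p(y_q)\,\frac{d(q)-d(q+1)}{2q+1}\qquad(q\geq\alpha).
\]
So the form is at least $\sum R_qa_j^2$, where
\[
R_q=\frac{2D_q-M_q-M_{q-2}}{2q-1}\quad(q\geq\alpha+2),\qquad R_{\alpha+1}=\frac{2D_{\alpha+1}-M_{\alpha+1}}{2\alpha+1}.
\]

First let $q=\alpha+1$. Then $q^2-\alpha^2=2q-1$ and $q^2-\beta^2\geq4q-4$, so $p(y_q)\leq3p(q^2)$. Also $d(q+1)\geq\frac38d(q)$, term by term in \eqref{d}. Hence
\[
R_{q}\geq \frac{p(q^2)\,d(q)}{8(4q^2-1)}\geq \frac1{8q}.
\]

Now let $q\geq\alpha+2$. Expanding $p(q^2)$ about $y_q$ and $p((q-1)^2)$ about $y_{q-2}$, we get
\begin{equation}\label{regroup}
\begin{split}
(2q-1)R_q={}&\Xi(q)-\Xi(q-2)-d(q)\big(2q^2+q+\tfrac12-\sigma\big)\\
&-d(q-1)\big(2q^2-5q+\tfrac72-\sigma\big),
\end{split}
\end{equation}
where $\Xi(q)=p(y_q)(d(q)+d(q+1))/(2q+1)$. This is linear in $d$, so we evaluate it on each term of \eqref{d}. Let
\[
e_m(q)=\prod_{i=0}^m\big(q(q-1)-i(i+1)\big)^{-1},\qquad e_{-1}=1,\qquad e_{-2}=q(q-1).
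\]
For $d(q)=1/((q-m)\cdots(q+m))$, the last two terms of \eqref{regroup} add up to $-(2q-1)\big(2e_{m-1}+(2m^2-m+\frac12-\sigma)e_m\big)$, and
\[
\Xi(q)=\big(e_{m-2}+(2m^2+1-\sigma)e_{m-1}+p(y_m)e_m\big)(q+1).
\]
Moreover $e_i(q+1)-e_i(q-1)=-(2i+2)(2q-1)e_{i+1}(q)$. It follows that
\[
R_q=\sum_{m=0}^{k-1}\theta_m\Big(-2m\,e_{m-1}+(2m+1)\big(\sigma-2m^2-\tfrac12\big)e_m-(2m+2)\,p(y_m)\,e_{m+1}\Big).
\]
This is affine in each of $\alpha^2$ and $\beta^2$, and $\partial R_q/\partial(\alpha^2)$ decreases in $\beta^2$. So it suffices to check that this derivative is positive at $\beta=k$, and to bound $R_q$ at $(\alpha,\beta)=(k+1,k-2)$ and $(k+1,k)$. By \eqref{theta} the coefficients are as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|cccc}
n& &e_0&e_1&e_2&e_3\\ \hline
4&R_q\text{ at }(3,0)&11/6&147/2&650/3&\\
4&R_q\text{ at }(3,2)&35/6&91/2&-130&\\
4&\partial R_q/\partial(\alpha^2)\text{ at }\beta=2&1&3&-20&\\ \hline
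6&R_q\text{ at }(4,1)&1/2&1309/10&2790&79002/5\\
6&R_q\text{ at }(4,3)&17/2&749/10&1350&-7182\\
6&\partial R_q/\partial(\alpha^2)\text{ at }\beta=3&1&7&44&-756
\end{array}
\]
Since $q\geq k+3$, we have $0<e_2\leq e_1/14$ when $n=4$, and $0<e_3\leq e_2/18$ when $n=6$. So each negative term is dominated by the term before it. We conclude that $R_q\geq e_0/2\geq1/(2q^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sign}(2)]
On a string of type $(2,0)$ we have $\sigma=(k+1)^2+(k-2)^2$. By \eqref{c}, \eqref{theta} and \eqref{d},
\[
2c_jd_j=1+\frac{\Lambda}{2j^2}+O(j^{-3}),\qquad \Lambda=2\theta_1-\sigma+\frac14=\frac14+\frac{2n-15}{3}.
\]
Let $h=\sum(-1)^jb_jw_j$ be a finite sum. By \eqref{first},
\[
\Phi_h'-\|h\|_*^2=-\frac12\sum(b_{j+1}-b_j)^2+\sum\Big(\frac{\Lambda}{2j^2}+O(j^{-3})\Big)b_jb_{j+1}.
\]
Take $b_j=\sqrt j\,\chi(T^{-1}\log j)$, where $\chi\in C_c^\infty(1,2)$ is nonzero. As $T\to\infty$, the right side equals
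\[
\frac T2\Big(\Lambda-\frac14\Big)\int_1^2\chi^2+O(1).
\]
If $n\geq8$, then $\Lambda>1/4$, and this is positive for large $T$.
\end{proof}

\end{document}
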